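\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\fin}{f^{\mathrm{in}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up for the defocusing Ginzburg--Landau equation]{Self-Similar Blow-up for the defocusing complex Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

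\begin{document}

\begin{abstract}
The complex Ginzburg--Landau equation $\partial_tu=\gamma u+e^{-i\theta}\Delta u-e^{-i\phi}|u|^{2\sigma}u$ on $\R^d$ lies between the semilinear heat equation ($\theta=0$) and the nonlinear Schr\"odinger equation ($|\theta|=\pi/2$). We prove that for every $\sigma>0$, every $\phi$ and every $0<|\theta|<\pi/2$, it has smooth, compactly supported data that blow up in finite time, provided that $d\sin^2\theta\geq C_\sigma$. This includes the defocusing equation with an arbitrarily small amount of dispersion, and gives a negative answer to its global regularity problem. For dissipative nonlinearities the condition on $d$ is sharp up to the value of $C_\sigma$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The complex Ginzburg--Landau equation}

We study the complex Ginzburg--Landau (CGL) equation
\begin{equation}\label{eq:cgl}
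\begin{cases}
\partial_tu=\gamma u+e^{-i\theta}\Delta u-e^{-i\phi}|u|^{2\sigma}u, & (x,t)\in\R^d\times\R_+,\\
u(\cdot,0)=u_0,
\end{cases}
\end{equation}
where $u$ is complex-valued, $\sigma>0$, $\gamma,\phi\in\R$ and $|\theta|<\pi/2$. The angle $\theta$ measures the strength of dispersion relative to diffusion. The equation describes oscillatory instabilities in extended systems \cite{AK}. It has also served as a model for the Navier--Stokes regularity problem \cite{BCDGG,DGL,LO}: for $|\phi|<\pi/2$ it has global weak solutions, whose regularity is known only under restrictions on the dimension. The problem \eqref{eq:cgl} is locally well posed in the space $C_0(\R^d)$ of continuous functions vanishing at infinity, and the solution is classical and can be continued as long as it is bounded.

We call the nonlinearity \emph{dissipative} if $\cos\phi\geq0$. There are two cases in which it is defocusing in the strongest sense. If $\phi=\theta$ and $\gamma=0$, both the mass $\int|u|^2$ and the positive energy $\int|\nabla u|^2+\frac1{\sigma+1}|u|^{2\sigma+2}$ decrease in time. If $\phi=\gamma=0$, the right-hand side of \eqref{eq:cgl} is a dissipative operator and the flow is a contraction in $L^2$.

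The regularity theory rests on two facts. First, for $\gamma=0$ the equation is invariant under $u\mapsto\tau^{1/(2\sigma)}u(\sqrt\tau x,\tau t)$, which preserves the norm of $L^{\sigma d}$. Second, for a dissipative nonlinearity, $e^{-\gamma t}\|u\|_{L^q}$ is nonincreasing whenever $2\leq q\leq2/(1-\cos\theta)$. Hence solutions are global if
\begin{equation}\label{eq:subcritical}
\sigma d\,(1-\cos\theta)<2
\end{equation}
(see Appendix~\ref{app:global}). When $\theta=0$ this covers all dimensions, in agreement with the maximum principle. When $\theta\neq0$ it does not. The question is whether the restriction on $d$ reflects a limitation of the estimates or the presence of singularities.

\subsection{Historical background}

Global existence for \eqref{eq:cgl} with a dissipative nonlinearity was studied by Ghidaglia--H\'eron \cite{GH}, Bartuccelli--Constantin--Doering--Gibbon--Gisself\"alt \cite{BCDGG}, Doering--Gibbon--Levermore \cite{DGL} and Ginibre--Velo \cite{GV1,GV2}, by means of $L^q$ and $H^1$ estimates. For monotone nonlinearities, Okazawa--Yokota \cite{OY} constructed unique global strong solutions in every dimension. Kostianko--Sun--Zelik \cite{KSZ} treated general monotone reaction-diffusion systems with a non-scalar diffusion matrix. The estimates behind these results do not bound the solution in $L^\infty$ when the dimension is large.

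The known singular solutions of \eqref{eq:cgl} rely on a focusing effect. When $\cos\phi<0$ the nonlinearity is a source, and blow-up was proved by Zaag \cite{Zaag}, Masmoudi--Zaag \cite{MZ} and Cazenave--Dickstein--Weissler \cite{CDW}, among others. Plech\'a\v{c}--\v{S}ver\'ak \cite{PS} computed branches of self-similar solutions that start from profiles of the focusing Schr\"odinger equation, so that $\theta$ and $\phi$ have opposite signs. Dahne--Figueras \cite{DF} gave a computer-assisted proof of the existence of such branches. To our knowledge, no singular solution was known with $|\theta|<\pi/2$ and $\phi=\theta$ or $\phi=0$.

More is known at the endpoint $\theta=\phi=\pm\pi/2$, which is the defocusing Schr\"odinger equation. After the examples of Tao \cite{Tao} for systems, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} proved blow-up for certain supercritical pairs $(d,\sigma)$. Self-similar blow-up was recently obtained in \cite{OAI} on $\mathbb T^{12}$ for large powers, and by Buck--Carballeira--G\'omez-Serrano--Shi \cite{BCGS} in dimensions three, four and five. See \cite{CIP,SWZ} for the defocusing wave equation. A perturbation of such Schr\"odinger solutions could only reach angles close to $\pm\pi/2$. On the parabolic side, singularities from smooth data are known for certain quasilinear systems \cite{SJ}. Mooney \cite{Moo} used spiraling self-similar solutions to produce them for linear equations with rough complex coefficients.

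Our approach comes from the work of G\'omez-Serrano--Pasquariello \cite{GP} on corner formation for gSQG fronts. They show that dispersion can create a self-similar singularity of \emph{small} amplitude. Their profile is a perturbation of an explicit solution of the linearized profile equation. The linearized operator is inverted by an explicit formula, up to one complex obstruction that measures an oscillatory tail, and this obstruction is absorbed by a complex parameter through a Lyapunov--Schmidt reduction and Brouwer's theorem. Related profiles appear in \cite{CCV} for the modified Korteweg--de Vries equation and in \cite{CCGGP} for capillary waves. In all of these works the profile keeps its tail. For \eqref{eq:cgl} the corresponding mode grows like a Gaussian, so it has to be removed entirely. We will show that in high dimension a small nonlinear term is able to do this.

\subsection{Main result}

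We prove that every amount of dispersion leads to blow-up in high dimension, whatever the power and the phase of the nonlinearity.

\begin{theorem}\label{thm:main}
For every $\sigma>0$ there is a constant $C_\sigma\geq4$ with the following property. Let $0<|\theta|<\pi/2$, let $\gamma,\phi\in\R$, and suppose that
\begin{equation}\label{eq:threshold}
d\sin^2\theta\geq C_\sigma .
\end{equation}
Then there exist $\lambda=\frac1{2\sigma}+i\kappa$ with $\kappa\in\R$, an exponent $\nu>0$, and a radial, nowhere vanishing profile $U\in C^\infty(\R^d)$ with
\[
|\nabla^jU(y)|\leq C_j\ang{y}^{-\frac1\sigma-j},\qquad j\geq0,
\]
such that the following holds. For every sufficiently small $T>0$ there is a radial datum $u_0\in C_c^\infty(\R^d)$ whose solution exists on $[0,T)$ and satisfies
\begin{equation}\label{eq:blowup}
\sup_{y\in\R^d}\Big|(T-t)^{\lambda}\,u\big(\sqrt{T-t}\,y,t\big)-U(y)\Big|\leq C\Big(1-\frac tT\Big)^{\nu},\qquad 0\leq t<T.
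\end{equation}
In particular, $|u(0,t)|\to\infty$ as $t\to T$.
\end{theorem}

Since $1-\cos\theta\leq\sin^2\theta$, Theorem~\ref{thm:main} and \eqref{eq:subcritical} determine the order of the critical dimension.

\begin{corollary}\label{cor:dimension}
Let $\cos\phi\geq0$ and $0<|\theta|<\pi/2$. Let $d_*$ be the smallest dimension $d\geq2$ in which some datum in $C_c^\infty(\R^d)$ blows up. Then
\[
\frac{2}{\sigma\sin^2\theta}\leq d_*\leq\frac{C_\sigma}{\sin^2\theta}+1 .
\]
Thus the CGL equation with a dissipative nonlinearity is globally regular in all dimensions if and only if $\theta=0$.
\end{corollary}

\begin{remark}
For $\sigma=1$ and $\phi=\gamma=0$, equation \eqref{eq:cgl} is the real system $\partial_tu=\mathsf a\,\Delta u-|u|^2u$ for $u\in\R^2$, where $\mathsf a$ is the rotation by the angle $-\theta$. So a reaction-diffusion system with a convex potential can blow up even if its diffusion matrix is within $\epsilon$ of the identity, and this happens in dimension $O(\epsilon^{-2})$.
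\end{remark}

\begin{remark}
The profile is small: $\|U\|_{L^\infty}^{2\sigma}\lesssim(d\sin^2\theta)^{-1/4}$. It also exists at the endpoint $|\theta|=\pi/2$ (Theorem~\ref{thm:profile}). The passage to compactly supported data uses $|\theta|<\pi/2$.
\end{remark}

\begin{remark}
The proof does not give a numerical value for $C_\sigma$. In particular, it does not decide what happens in the lowest supercritical dimensions.
\end{remark}

\section{Main Ideas of the Proof}\label{sec:ideas}

The proof has three steps.
\begin{enumerate}
\item Correct an explicit approximate profile, separately near the origin and near infinity (Theorems~\ref{thm:linear} and~\ref{thm:nonlinear}).
\item Choose the parameters so that the two pieces match (Theorems~\ref{thm:inner} and~\ref{thm:profile}).
\item Truncate the profile at infinity (Theorem~\ref{thm:localization}).
\end{enumerate}
This section fixes the equations and describes the argument informally.

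\subsection{General Setup}

By complex conjugation we may assume that $\theta>0$, and we may take $|\phi|\leq\pi$. Set
\[
\lambda_0=\frac1{2\sigma},\qquad\lambda=\lambda_0+i\kappa,\qquad c=\frac d2-1,\qquad\Lambda=2\sqrt c\,\sin\theta .
\]
The large parameter is $\Lambda$. Note that $\Lambda^2\geq d\sin^2\theta$ for $d\geq4$. The function $(T-t)^{-\lambda}U(x/\sqrt{T-t})$ solves \eqref{eq:cgl} with $\gamma=0$ if and only if
\begin{equation}\label{eq:profile}
e^{-i\theta}\Delta U-\tfrac12y\cdot\nabla U-\lambda U=e^{-i\phi}|U|^{2\sigma}U .
\end{equation}
We look for $U$ in the form
\begin{equation}\label{eq:U}
U(y)=e^{f(s)},\qquad s=\log\frac{|y|^2}{4c}+i\theta,
\end{equation}
with $f$ holomorphic in a strip around the line $\im s=\theta$. The reflection across this line acts on points and functions by
\[
s^*=\ov s+2i\theta,\qquad f^*(s)=\ov{f(s^*)} .
\]
We have $(f^*)'=(f')^*$, and $f^*=\ov f$ on the line. Dividing \eqref{eq:profile} by $U$, we see that it suffices to solve
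\begin{equation}\label{eq:f}
f''+(f')^2+c(1-e^s)f'=ce^s(\lambda+m),\qquad m=e^{-i\phi}e^{\sigma(f+f^*)} .
\end{equation}

\subsection{Fixed Point Argument}

If we drop $m$ and keep only the terms of \eqref{eq:f} that carry the factor $c$, we find the approximate solution
\[
\ov f(s)=a-\lambda\log(1-e^s),\qquad \ov f{}'=\lambda\omega,\qquad\omega(s):=\frac{e^s}{1-e^s},\qquad a\in\C .
\]
It has the right behavior both at $y=0$ and at infinity. It is singular at $s=0$, and its reflection is singular at $s=2i\theta$. We work in the strip between these two points.

The equation for the correction has the form $q'-\Phi'q=-F$, where
\[
\Phi(s)=c(e^s-s).
\]
The homogeneous solution $e^{\Phi}$ is the unwanted mode. It oscillates at infinity if $\theta=\pi/2$, and it grows like a Gaussian in $y$ if $\theta<\pi/2$. The equation for $q$ can be integrated starting from either end of the strip, and the two results differ by $e^\Phi$ times the number $\int e^{-\Phi}F\,ds$. This number plays the role of the obstruction functional of \cite{GP}. We therefore solve \eqref{eq:f} on the two halves of the strip by a contraction argument, and we are left with a finite-dimensional matching problem.

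\subsection{The Inner Problem}

The phase $\Phi$ has a saddle at $s=0$, and the obstruction is generated there, at a complex value of $|y|$. In the variable $\xi=\sqrt c\,s$, the second singularity $2i\theta$ lies at a distance comparable to $\Lambda$. When $\Lambda$ is large, $f^*$ is therefore nearly constant near the saddle. After subtracting a constant from $f$, equation \eqref{eq:f} reduces to
\begin{equation}\label{eq:inner}
f''+(f')^2-\xi f'=\lambda_0+Ae^{\sigma f},\qquad f\sim-\lambda_0\log(-\xi).
\end{equation}
This is where \eqref{eq:threshold} comes from. The modulus of the complex number $A$ is set by the amplitude $\re a$, and its argument is set by $\kappa\log\Lambda$. The phase $\phi$ is absorbed into $A$, which explains why the sign of the nonlinearity plays no role.

Equation \eqref{eq:inner} contains no complex conjugate. Consequently the obstruction becomes an \emph{entire} function $S(A)$. We do not compute it. We show that it has finite order and that it tends to zero in a sector of opening larger than $\pi$. No function of the form $e^{\text{polynomial}}$ does this, so $S$ must vanish somewhere. An isolated zero of a holomorphic function has positive degree, so it persists for large $\Lambda$.

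Inner equations at complex singularities are a standard tool in exponential asymptotics \cite{KS,HM}. Finding zeros by ruling out exponentials is familiar from the theory of resonances \cite{DZ}.

\subsection{Organization of the Paper}

In Section~\ref{sec:fixed} we state the intermediate results and deduce Theorem~\ref{thm:main} from them. Section~\ref{sec:analysis} contains the matching lemma and the passage to the inner limit. Section~\ref{sec:inner} solves the inner problem. The linear and nonlinear estimates are proved in Sections~\ref{sec:linear} and~\ref{sec:nonlinear}, and the profile is truncated in Section~\ref{sec:localization}. Appendix~\ref{app:global} recalls the proof of global existence under \eqref{eq:subcritical}.

\subsection{Notation}

We write $s=\rho+i\alpha$ and $\ang y=(1+|y|^2)^{1/2}$. In Sections~\ref{sec:fixed}--\ref{sec:nonlinear}, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\sigma$, unless we say otherwise. Logarithms and powers are principal, except that for $\im\xi\geq0$ we set
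\[
L(\xi)=\log(-\xi):=\log|\xi|+i(\arg\xi-\pi),\qquad0\leq\arg\xi\leq\pi .
\]
A function is called holomorphic on a closed region if it is continuous there and holomorphic in the interior. For the solutions constructed below, the derivatives that appear in the equations are continuous up to the boundary, so the equations also hold along the boundary.

\section{Fixed Point Argument}\label{sec:fixed}

We begin with the inner problem. For $R>0$ let $H_\pm=\{iR\pm t:t\geq0\}$.

\begin{theorem}[Inner solutions]\label{thm:inner}
There exist $A_0\in\C\setminus\{0\}$, $0<\varepsilon\leq\min\{|A_0|/2,\lambda_0,1\}$ and $R_1$, depending only on $\sigma$, such that the following holds for $R\geq R_1$ and $B:=1+5|A_0|$.
\begin{enumerate}
\item For $|A|\leq B$, the equation in \eqref{eq:inner} has exactly one solution $\fin_\pm(\cdot\,;A)$ on $H_\pm$ such that $\fin_\pm+\lambda_0L\to0$ and $|\xi|\,|\partial_\xi\fin_\pm|$ is bounded as $|\xi|\to\infty$. The number $\partial_\xi\fin_\pm(iR;A)$ is holomorphic in $A$.
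\item The function $\mc D(A)=\partial_\xi\fin_-(iR;A)-\partial_\xi\fin_+(iR;A)$ vanishes at $A_0$ and at no other point of the disc $|A-A_0|\leq\varepsilon$.
\end{enumerate}
\end{theorem}

Next we define the spaces. Throughout we assume that
\begin{equation}\label{eq:standing}
0<\theta\leq\frac\pi2,\qquad R\geq2,\qquad\Lambda\geq4R^2,\qquad\delta:=\frac R{\sqrt c} .
\end{equation}
These conditions imply $c\geq4R^4$ and $\delta\leq\min\{\theta/2,1/4\}$. The strip and its two halves,
\[
\Sigma=\{\delta\leq\alpha\leq2\theta-\delta\},\qquad\Sigma_\pm=\Sigma\cap\{\pm\rho\geq0\},
\]
are invariant under $s\mapsto s^*$. We use the weights
\begin{gather*}
N(s)=\min\{|s|,1\},\qquad D(s)=\min\{N(s),N(s^*)\},\qquad h=(\sqrt c\,D)^{-1/2},\\
b(s)=\min\{1,e^\rho\},\qquad\eta(s)=\min\{e^\rho,e^{-\rho/2}\}.
\end{gather*}
The functions $N$ and $D$ are $1$-Lipschitz, and on $\Sigma$ we have $\delta\leq D\leq N$, $h\leq R^{-1/2}$ and $\eta\leq b$. Let $X_\pm$ and $Y_\pm$ be the Banach spaces of holomorphic functions on $\Sigma_\pm$ with the norms
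\[
\|g\|_X=\sup\frac{N|g|}{h\eta},\qquad\|F\|_Y=\sup\frac{ND|F|}{b}.
\]

\begin{theorem}[Linear inverse]\label{thm:linear}
There are linear operators $\mc T_\pm:Y_\pm\to X_\pm$ such that
\[
(\mc T_\pm F)'=\Phi'\,\mc T_\pm F-F,\qquad\|\mc T_\pm F\|_X\lesssim R^{-1/2}\|F\|_Y .
\]
\end{theorem}

Given $a\in\C$, $\kappa\in\R$ and $g\in X_\pm$, define on $\Sigma_\pm$
\begin{equation}\label{eq:defs}
r(s)=\mp\int_0^\infty g(s\pm t)\,dt,\qquad f=a-\lambda\log(1-e^s)+r,\qquad P=f'=\lambda\omega+g .
\end{equation}
Let $m$ be as in \eqref{eq:f}, and set
\begin{equation}\label{eq:H}
F=P^2+(\lambda+m)\,\omega(1+\omega)+\sigma m(P+P^*)\,\omega,\qquad\mc H_\pm(g)=m\omega+\mc T_\pm F .
\end{equation}
The size of the nonlinearity is measured by
\begin{equation}\label{eq:A}
\mc A(a,\kappa)=e^{-i\phi+2\sigma\re a}\,c^{\sigma\lambda/2}\,(1-e^{-2i\theta})^{-\sigma\ov\lambda}.
\end{equation}

\begin{theorem}[Nonlinear estimates]\label{thm:nonlinear}
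There exist $B_1$ and $R_2$, depending only on $\sigma$, such that for $R\geq R_2$, $|\kappa|\leq1$ and $|\mc A(a,\kappa)|\leq B$, the map $\mc H_\pm$ is a contraction of the closed ball of radius $B_1$ in $X_\pm$. Its fixed point depends continuously on $(a,\kappa)$. The corresponding function $f=f_\pm(\cdot\,;a,\kappa)$ solves \eqref{eq:f} on $\Sigma_\pm$ and satisfies
\begin{equation}\label{eq:bounds}
|r|\leq1,\qquad|r|\lesssim(\sqrt c\,N)^{-1/2},\qquad|f'|\lesssim\frac bN,\qquad|m|\lesssim h .
\end{equation}
Moreover, $|r|\lesssim\eta$ for $|\rho|\geq1$.
\end{theorem}

The two halves of the strip meet along the segment $I=\{i\alpha:\delta\leq\alpha\leq2\theta-\delta\}$. The next two results reduce the matching along $I$ to two complex equations, and identify the limit of the first one.

\begin{proposition}[Matching]\label{prop:matching}
There is $R_3\geq R_2$, depending only on $\sigma$, with the following property. Let $R\geq R_3$ and let $f_\pm=f_\pm(\cdot\,;a_\pm,\kappa)$ be given by Theorem~\ref{thm:nonlinear}, with $|a_+-a_-|\leq1$. If
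\[
f_-'(i\delta)=f_+'(i\delta)\qquad\text{and}\qquad f_-(2i\theta-i\delta)=f_+(2i\theta-i\delta),
\]
then $f_-=f_+$ and $f_-'=f_+'$ on all of $I$.
\end{proposition}

\begin{proposition}[Inner limit]\label{prop:limit}
Fix $R\geq\max\{R_1,R_2\}$. Consider a sequence of parameters $(d,\theta,\phi,a,\kappa)$ as in Theorem~\ref{thm:nonlinear} along which $\Lambda\to\infty$, $\kappa\to0$ and $\mc A(a,\kappa)\to A$. Then
\[
c^{-1/2}f_\pm'(i\delta;a,\kappa)\longrightarrow\partial_\xi\fin_\pm(iR;A).
\]
\end{proposition}

With these statements we can construct the profile.

\begin{theorem}[Existence of the profile]\label{thm:profile}
There is $C_\sigma\geq4$ such that for $0<\theta\leq\pi/2$, $|\phi|\leq\pi$ and $d\sin^2\theta\geq C_\sigma$, equation \eqref{eq:profile} has a smooth, radial, nowhere vanishing solution $U$ for some $\kappa\in\R$. It satisfies
\[
\|U\|_{L^\infty}^{2\sigma}\lesssim(d\sin^2\theta)^{-1/4},\qquad|\nabla^jU(y)|\leq C_j\ang y^{-\frac1\sigma-j}\quad(j\geq0),
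\]
where $C_j$ may depend on all the parameters.
\end{theorem}

\begin{proof}
Fix $R=\max\{2,R_1,R_3\}$, and let
\[
\mathbb B=\{(A,\beta)\in\C^2:|A-A_0|\leq\varepsilon,\ |\beta|\leq\varepsilon\}.
\]
Choose a continuous branch of $\arg A$ on the disc $|A-A_0|\leq\varepsilon$. Since $1-e^{-2i\theta}=2\sin\theta\,e^{i(\pi/2-\theta)}$, formula \eqref{eq:A} gives
\[
\arg\mc A(a,\kappa)=\sigma\kappa\log\Lambda-\phi-\frac\pi4+\frac\theta2\pmod{2\pi}.
\]
For $(A,\beta)\in\mathbb B$ we therefore set
\[
\kappa=\frac{\arg A+\phi+\pi/4-\theta/2}{\sigma\log\Lambda}.
\]
We let $a_-$ be the real number for which $\mc A(a_-,\kappa)=A$, and we put $a_+=a_-+\beta$. Then $\mc A(a_+,\kappa)=Ae^{2\sigma\re\beta}$. Both amplitudes have modulus at most $\frac32e|A_0|\leq B$, and $|\kappa|\lesssim1/\log\Lambda$. So Theorem~\ref{thm:nonlinear} applies for large $\Lambda$. It gives functions $f_\pm=f_\pm(\cdot\,;a_\pm,\kappa)$ and a continuous map $\mc M:\mathbb B\to\C^2$,
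\[
\mc M(A,\beta)=\Big(c^{-1/2}(f_-'-f_+')(i\delta),\ (f_+-f_-)(2i\theta-i\delta)\Big).
\]

At the point $2i\theta-i\delta$ we have $N\gtrsim\theta$. By \eqref{eq:bounds}, the second component of $\mc M$ equals $\beta+O(\Lambda^{-1/2})$. Together with Proposition~\ref{prop:limit} and the compactness of $\mathbb B$, this shows that as $\Lambda\to\infty$ the map $\mc M$ converges to
\[
\mc M_\infty(A,\beta)=\Big(\partial_\xi\fin_-(iR;A)-\partial_\xi\fin_+\big(iR;Ae^{2\sigma\re\beta}\big),\ \beta\Big),
\]
uniformly on $\mathbb B$ and uniformly in $\theta$ and $\phi$.

Replacing $\re\beta$ by $t\re\beta$, $0\leq t\leq1$, deforms $\mc M_\infty$ into the map $(\mc D(A),\beta)$. By Theorem~\ref{thm:inner}, the only zero of each map in this homotopy is $(A_0,0)$. Hence the Brouwer degree of $\mc M_\infty$ on $\mathbb B$ is the multiplicity of $A_0$ as a zero of $\mc D$, which is positive. It follows that $\mc M$ has a zero in $\mathbb B$ whenever $\Lambda$ exceeds a constant depending only on $\sigma$. This defines $C_\sigma$.

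At such a zero, Proposition~\ref{prop:matching} and Morera's theorem show that $f_-$ and $f_+$ are the restrictions of one holomorphic solution $f$ of \eqref{eq:f} on $\Sigma$. Define $U$ by \eqref{eq:U}. It solves \eqref{eq:profile} for $y\neq0$. As $y\to0$ we have $f\to a_-$ and $f'=O(|y|^2)$. Thus $U$ extends to a nowhere vanishing $C^1$ function, which solves \eqref{eq:profile} on $\R^d$ in the sense of distributions. It is smooth by elliptic regularity.

For $\rho\geq1$, the functions $f+\lambda s$ and $f'$ are bounded on $\Sigma$. Cauchy's estimates then bound all derivatives of $f$ on the half-line $\alpha=\theta$, $\rho\geq2$, which gives the decay of $\nabla^jU$. Finally, on the line $\alpha=\theta$ we have $D\gtrsim\theta$, so $|U|^{2\sigma}=|m|\lesssim h\lesssim\Lambda^{-1/2}$.
\end{proof}

The last ingredient removes the slow decay of $U$.

\begin{theorem}[Localization]\label{thm:localization}
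Let $|\theta|<\pi/2$, and let $U$ be a smooth radial solution of \eqref{eq:profile} with $\re\lambda=\lambda_0$ and $|\nabla^jU|\leq C_j\ang y^{-1/\sigma-j}$. There exist $\gamma_0,\nu>0$ such that, for $|\gamma|\leq\gamma_0$, some radial $u_0\in C_c^\infty(\R^d)$ generates a solution of \eqref{eq:cgl} on $[0,1)$ that satisfies \eqref{eq:blowup} with $T=1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\theta>0$ and $|\phi|\leq\pi$. Let $U$ be given by Theorem~\ref{thm:profile}, and let $T|\gamma|\leq\gamma_0$. Let $\tilde u$ be the solution given by Theorem~\ref{thm:localization} with $T\gamma$ in place of $\gamma$. Then $u(x,t)=T^{-\lambda}\tilde u(x/\sqrt T,t/T)$ solves \eqref{eq:cgl} and satisfies \eqref{eq:blowup}. Since $U(0)\neq0$, it blows up at the origin at time $T$.
\end{proof}

\section{Analysis of the Equation}\label{sec:analysis}

We first check that the fixed point problem encodes the profile equation.

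\begin{lemma}\label{lem:equivalence}
Let $g\in X_\pm$ be such that $F\in Y_\pm$ and $g=\mc H_\pm(g)$. Then $f$ solves \eqref{eq:f}.
\end{lemma}

\begin{proof}
Let $q=\mc T_\pm F$, so that $P=(\lambda+m)\omega+q$. We have $\omega'=\omega(1+\omega)$ and $m'=\sigma m(P+P^*)$. Hence, by \eqref{eq:H},
\[
P'=\Phi'q-F+(\lambda+m)\omega(1+\omega)+\sigma m(P+P^*)\omega=\Phi'q-P^2 .
\]
Since $\Phi'=c(e^s-1)$, we have $\Phi'q=c(e^s-1)P+ce^s(\lambda+m)$. This is \eqref{eq:f}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:matching}]
Let $p=f_-'-f_+'$, $Y(\alpha)=|p(i\alpha)|$ and $M=\max_I|f_--f_+|$. Note that $M\leq3$. Since $f_-=f_+$ at the upper end of $I$,
\begin{equation}\label{eq:MY}
M\leq\int_\delta^{2\theta-\delta}Y\,d\alpha .
\end{equation}
Subtracting the two equations \eqref{eq:f} gives
\[
p'=(\Phi'-f_-'-f_+')\,p+ce^s(m_--m_+).
\]
The segment $I$ is invariant under reflection, so $|m_--m_+|\lesssim hM$ on $I$. On $I$ we also have $D\leq\min\{\alpha,\pi-\alpha\}$, and therefore
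\[
\re(i\Phi')=-c\sin\alpha\leq-\frac{cD}2,\qquad|f_\pm'|\lesssim\frac1D\leq\frac{cD}{R^2}.
\]
For large $R$ we obtain, for almost every $\alpha$,
\[
Y'\leq-\frac{cD}4\,Y+Cc\,hM,\qquad Y(\delta)=0 .
\]
Multiply by $4/(cD)$ and integrate over $I$. An integration by parts gives $-\int Y'/D\leq\int Y/D^2$. Also $cD^2\geq R^2$, and $\int h/D\lesssim c^{-1/4}\delta^{-1/2}=R^{-1/2}$. Thus
\[
\int Y\,d\alpha\leq\frac4{R^2}\int Y\,d\alpha+CR^{-1/2}M .
\]
If $R$ is large, this inequality and \eqref{eq:MY} force $Y\equiv0$ and $M=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Note that $c\to\infty$. For $\xi\in H_\pm$ let $s=\xi/\sqrt c$, which lies on the lower edge of $\Sigma_\pm$, and set
\[
\hat f(\xi)=f_\pm(s)-a-\frac\lambda2\log c=-\lambda\log\big(\sqrt c\,(1-e^s)\big)+r(s).
\]
By \eqref{eq:f} and \eqref{eq:A},
\begin{equation}\label{eq:fhat}
\hat f''+(\hat f')^2+\sqrt c\,(1-e^s)\hat f'=e^s\big(\lambda+\mc A(a,\kappa)\,\Theta\,e^{\sigma\hat f}\big),
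\end{equation}
where
\[
\Theta=(1-e^{s-2i\theta})^{-\sigma\ov\lambda}\,(1-e^{-2i\theta})^{\sigma\ov\lambda}\,e^{\sigma r^*(s)} .
\]
Let $\xi$ range over a compact subset of $H_\pm$. Then $|s|/|1-e^{-2i\theta}|=|\xi|/\Lambda\to0$. Moreover $N(s^*)\gtrsim\theta$, so $|r^*(s)|\lesssim\Lambda^{-1/2}$ by \eqref{eq:bounds}. Hence $\Theta\to1$, and $\sqrt c\,(1-e^s)\to-\xi$, uniformly on this compact set.

Once $|s|\leq1$ we have $\sqrt c\,N(s)=|\xi|$, and \eqref{eq:bounds} gives
\[
|r(s)|\lesssim|\xi|^{-1/2},\qquad|\hat f'(\xi)|\lesssim|\xi|^{-1}.
\]
By \eqref{eq:fhat} and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence that converges in $C^2_{\mathrm{loc}}(H_\pm)$. The limit solves the equation in \eqref{eq:inner}, differs from $-\lambda_0L$ by $O(|\xi|^{-1/2})$, and has derivative $O(|\xi|^{-1})$. By Theorem~\ref{thm:inner} it equals $\fin_\pm(\cdot\,;A)$. Evaluating $\hat f'$ at $\xi=iR$ proves the claim.
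\end{proof}

\section{Construction of the Inner Solutions}\label{sec:inner}

In this section we prove Theorem~\ref{thm:inner}. All implicit constants are independent of $A$ and $R$.

\subsection{A Change of Unknown}

We will need large values of $A$, for which the nonlinear term in \eqref{eq:inner} is not small. We therefore use an unknown adapted to the first-order equation $-\xi f'=\lambda_0+Ae^{\sigma f}$. For $\ell\in\C$ let
\[
w(\ell)=2\sigma Ae^{-\ell/2},\qquad M(\ell)=\frac{\lambda_0w(\ell)}{1-w(\ell)},\qquad K(\ell)=\lambda_0+(1+\sigma)M(\ell),
\]
and consider the equation
\begin{equation}\label{eq:ell}
\ell''-\xi\ell'+1=K(\ell)\,(\ell')^2 .
\end{equation}
Suppose that $|w(\ell)|\leq1/2$, and set
\begin{equation}\label{eq:f_ell}
f=-\lambda_0\ell-2\lambda_0\log\big(1-w(\ell)\big).
\end{equation}
Then $Ae^{\sigma f}=M(\ell)$ and $f'=-(\lambda_0+M)\ell'$. The derivative of $M(\ell(\xi))$ is $\sigma Mf'$, and we find
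\[
f''+(f')^2-\xi f'-\lambda_0-Ae^{\sigma f}=-(\lambda_0+M)\big(\ell''-\xi\ell'+1-K(\ell)(\ell')^2\big).
\]
Since $\lambda_0+M=\lambda_0/(1-w)\neq0$, the equations \eqref{eq:inner} and \eqref{eq:ell} are equivalent in this range. When $Ae^{\sigma f}$ is small, the inverse of \eqref{eq:f_ell} is
\begin{equation}\label{eq:ell_f}
\ell=-2\sigma f+2\log\big(1+2\sigma Ae^{\sigma f}\big).
\end{equation}

We solve \eqref{eq:ell} on the regions
\[
\Omega_\pm=\{\xi:|\xi|\geq R,\ \im\xi\geq0,\ \pm\re\xi\geq0\}.
\]

\begin{definition}
The pair $(A,R)$ is \emph{admissible} if $|1-w(L(\xi)+\zeta)|\geq1/10$ for all $\xi\in\Omega_+\cup\Omega_-$ and all $|\zeta|\leq1/4$.
\end{definition}

For an admissible pair, $M$, $K$ and their derivatives are $O(1)$ at all these points $L(\xi)+\zeta$. We will use two kinds of admissible pairs.
\begin{enumerate}
\item[(i)] If $R\geq(8\sigma|A|)^2$, then $|w|\leq e^{1/8}/4<1/2$ at these points, so $(A,R)$ is admissible.
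\item[(ii)] Let $\mc G=\{A\neq0:\frac14\leq\arg A\leq\frac{3\pi}2-\frac14\}$. Since $-\pi\leq\im L\leq0$, for $A\in\mc G$ the argument of $w$ at these points lies in $[\frac18,2\pi-\frac18]$. Hence $|1-w|\geq\sin\frac18>\frac1{10}$, and $(A,R)$ is admissible for every $R$.
\end{enumerate}
The sector $\mc G$ has opening larger than $\pi$.

\begin{lemma}\label{lem:sectorial}
There is $R_0=R_0(\sigma)$ such that, for every admissible pair with $R\geq R_0$, equation \eqref{eq:ell} has holomorphic solutions $\ell_\pm$ on $\Omega_\pm$ with
\begin{equation}\label{eq:ell_bounds}
|\ell_\pm-L|\leq\frac14,\qquad|\ell_\pm-L|\lesssim\frac1{|\xi|},\qquad\Big|\ell_\pm'-\frac1\xi\Big|\lesssim\frac1{|\xi|^2}.
\end{equation}
They are holomorphic in $A$ on the disc $8\sigma|A|<\sqrt R$. Suppose that $\ell$ solves \eqref{eq:ell} on a half-line $\{\xi_0\pm t:t\geq0\}\subset\Omega_\pm$, that $\ell-L\to0$, and that $\xi\ell'$ is bounded. Then $\ell=\ell_\pm$ for large $t$. In particular, $\ell_\pm$ does not depend on the choice of $R$.
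\end{lemma}

\begin{proof}
With $q=\ell'-1/\xi$, equation \eqref{eq:ell} becomes
\[
q'=\xi q+G,\qquad G=\xi^{-2}+K(\ell)(\xi^{-1}+q)^2 .
\]
We solve the system
\begin{equation}\label{eq:q_integral}
q(\xi)=\mp\int_0^\infty e^{\mp\xi t-t^2/2}\,G(\xi\pm t)\,dt,\qquad\ell(\xi)=L(\xi)\mp\int_0^\infty q(\xi\pm t)\,dt
\end{equation}
for holomorphic $q$, in the norm $\|q\|=\sup|\xi|^2|q|$. On $\Omega_\pm$ we have $|e^{\mp\xi t}|\leq1$ and $|\xi\pm t|^2\geq|\xi|^2+t^2$. In particular $|\ell-L|\leq\pi\|q\|/(2|\xi|)$.

If $\|q\|\leq C_1$ and $R\geq2\pi C_1$, then $|\ell-L|\leq1/4$ and $|q|\leq1/|\xi|$. Hence $\|G\|\leq1+4\sup|K|$. So the map defined by \eqref{eq:q_integral} preserves the ball of radius $C_1:=2(1+4\sup|K|)$. Its Lipschitz constant on this ball is $O(1/R)$, so it is a contraction for $R\geq R_0$. This gives \eqref{eq:ell_bounds}. The iterates starting from $q=0$ are holomorphic in $A$, and so is their limit.

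Now let $\ell$ be a solution on a half-line as in the statement. Then $q$ is bounded, $\xi^2G$ is bounded, and the homogeneous solution $e^{\xi^2/2}$ is unbounded. Therefore \eqref{eq:q_integral} holds far out on the half-line. Since $\int_0^\infty e^{-t|\re\xi|}dt=1/|\re\xi|$, the function $\xi^3q$ is bounded there. So $q$ belongs to the ball of radius $C_1$ on a smaller half-line. On that half-line \eqref{eq:q_integral} is again a contraction, and thus $\ell=\ell_\pm$.
\end{proof}

\subsection{The Obstruction}

The regions $\Omega_\pm$ meet along the ray $\xi=iy$, $y\geq R$. On this ray set
\[
v(y)=\ell_-(iy)-\ell_+(iy),\qquad p(y)=\ell_-'(iy)-\ell_+'(iy),\qquad w_y=w(L(iy)).
\]

\begin{lemma}\label{lem:stokes}
After increasing $R_0$, the following holds for every admissible pair with $R\geq R_0$. We have $|v|\leq|p|$ on $[R,\infty)$. The limit
\[
S(A)=\lim_{y\to\infty}e^{y^2/2}y^{-2\lambda_0}p(y)
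\]
exists and defines an entire function of $A$, and
\begin{equation}\label{eq:S_size}
|S(A)|\approx e^{R^2/2}R^{-2\lambda_0}\,|1-w_R|^{-n}\,|p(R)|,\qquad n:=4\lambda_0(1+\sigma).
\end{equation}
\end{lemma}

\begin{proof}
Subtracting the equations for $\ell_\pm$ and using \eqref{eq:ell_bounds}, we get
\begin{equation}\label{eq:vp}
\frac{dv}{dy}=ip,\qquad\frac{dp}{dy}=\Big(-y+\frac{2K(L(iy))}y+O(y^{-2})\Big)p+O(y^{-2})\,v .
\end{equation}
Suppose that $|v|>|p|$ at some point $y_1$, and let $\vartheta=|p|/|v|$. If $R_0$ is large, then as long as $\vartheta\leq1$ we have $|v|'\geq-|v|$ and
\[
\vartheta'\leq-3\vartheta+\vartheta^2+Cy^{-2}\leq-2\vartheta+Cy^{-2},\qquad Cy^{-2}\leq1 .
\]
Thus $v\neq0$ and $\vartheta<1$ on all of $[y_1,\infty)$. Integrating the inequality shows that $\int_{y_1}^\infty\vartheta\,dy<\infty$. Since $|(\log|v|)'|\leq\vartheta$, the function $v$ does not tend to zero. This contradicts \eqref{eq:ell_bounds}. Hence $|v|\leq|p|$.

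The last term in \eqref{eq:vp} is therefore $O(y^{-2})|p|$. Since $dw_y/dy=-w_y/(2y)$, we have
\[
\frac{2K(L(iy))}y=\frac d{dy}\Big(2\lambda_0\log y+n\log(1-w_y)\Big),
\]
where we use the continuous branch of $\log(1-w_y)$ that vanishes at $y=\infty$. Consequently the function
\[
Z(y)=e^{y^2/2}y^{-2\lambda_0}(1-w_y)^{-n}p(y)
\]
satisfies $|Z'|\lesssim y^{-2}|Z|$. It follows that $Z$ has a limit $S(A)$, that $|S(A)|\approx|Z(R)|$, and that $|Z(y)-S(A)|\lesssim|Z(R)|/y$. This proves \eqref{eq:S_size}. On the disc $8\sigma|A|<\sqrt R$, the function $Z(y)$ is holomorphic in $A$ and the convergence is uniform. Since $R$ is arbitrary, $S$ is entire.
\end{proof}

\begin{proposition}\label{prop:zero}
We have $S(0)\neq0$, and $S$ has a zero in $\C$.
\end{proposition}

\begin{proof}
Let $A=0$, so that $K=\lambda_0$. The functions $e^{-\lambda_0\ell_\pm}$ solve the linear equation
\[
\psi''-\xi\psi'=\lambda_0\psi,
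\]
and therefore extend to entire solutions. If $S(0)=0$, then $p(R)=v(R)=0$ by Lemma~\ref{lem:stokes}, so the two extensions coincide. We obtain a nonzero solution $\psi$ such that $\psi$ and $\psi'$ are bounded on the real axis. Multiplying the equation by $e^{-\xi^2/2}\ov\psi$ and integrating over $\R$ gives
\[
\int_\R\big(|\psi'|^2+\lambda_0|\psi|^2\big)e^{-\xi^2/2}\,d\xi=0,
\]
which is impossible. Hence $S(0)\neq0$.

Next we apply \eqref{eq:S_size} twice, noting that $|p(R)|\lesssim1$. For arbitrary $A$ we use (i) with $R=\max\{R_0,(8\sigma|A|)^2\}$. For $A\in\mc G$ we use (ii) with $R=R_0$, in which case $|w_{R_0}|\approx|A|$. This gives
\[
|S(A)|\leq e^{C(1+|A|^4)}\quad\text{on }\C,\qquad S(A)\to0\quad\text{as }A\to\infty\text{ in }\mc G .
\]
Suppose that $S$ has no zeros. By Hadamard's factorization theorem, $S=e^{\Pi}$ for a polynomial $\Pi$, and $\re\Pi\to-\infty$ in $\mc G$. In particular $\Pi$ is not constant. But $\mc G$ has opening larger than $\pi$, so it contains a ray on which the leading term of $\Pi$ has positive real part. On this ray $\re\Pi\to+\infty$, a contradiction.
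\end{proof}

\subsection{The Proof of Theorem~\ref{thm:inner}}

Let $A_0\neq0$ be a zero of $S$. Since $S\not\equiv0$, we can choose $\varepsilon$ in the required range so that $S$ has no other zero in $|A-A_0|\leq\varepsilon$. Let $R\geq R_1>\max\{R_0,(8\sigma B)^2\}$. Then (i) applies for all $|A|\leq B$.

Define $\fin_\pm$ from $\ell_\pm$ by \eqref{eq:f_ell}. By Lemma~\ref{lem:sectorial}, these functions solve \eqref{eq:inner}, have the stated asymptotics, and are holomorphic in $A$. If $f$ is another solution on $H_\pm$ with these asymptotics, then \eqref{eq:ell_f} defines, for large $|\xi|$, a solution of \eqref{eq:ell} with $\ell-L\to0$ and $\xi\ell'$ bounded. Hence $f=\fin_\pm$ for large $|\xi|$, and then on all of $H_\pm$ by uniqueness for the initial value problem. This proves (1).

For (2), we evaluate $f'=-(\lambda_0+M)\ell'$ at $\xi=iR$:
\[
\mc D(A)=-\big(\lambda_0+M(\ell_-)\big)\,p(R)-\big(M(\ell_-)-M(\ell_+)\big)\,\ell_+' .
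\]
The first term has modulus comparable to $|p(R)|$, because $|w|\leq1/2$. The second is $O(|v(R)|/R)=O(|p(R)|/R)$. If $R_1$ is large, then $|\mc D(A)|\approx|p(R)|$. By \eqref{eq:S_size}, $\mc D$ and $S$ have the same zeros in $|A|\leq B$. \qed

\section{Linear Inverse}\label{sec:linear}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We define
\[
\mc T_\pm F(s)=-\int_{\Gamma_s}e^{\Phi(s)-\Phi(\zeta)}F(\zeta)\,d\zeta,
\]
where $\Gamma_s$ is the following path from infinity to $s=\rho+i\alpha$ inside $\Sigma_\pm$.
\begin{itemize}
\item On $\Sigma_-$, it is the horizontal half-line from $-\infty+i\alpha$ to $s$.
\item On $\Sigma_+$, it follows the lower edge from $+\infty+i\delta$ to $\rho+i\delta$, and then goes up vertically to $s$.
\end{itemize}
The estimates below show that the integrals converge. The result is holomorphic and solves $q'=\Phi'q-F$. On $\Sigma_+$ this follows from Cauchy's theorem, and on $\Sigma_-$ from Cauchy's theorem and the uniform decay of $e^{-\Phi}F$ as $\rho\to-\infty$.

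Since $N$ and $D$ are $1$-Lipschitz and at least $c^{-1/2}$, and since $b(\zeta)\leq b(s)$ on $\Gamma_s$, we have
\begin{equation}\label{eq:slow}
|F(\zeta)|\leq\|F\|_Y\,\frac{b(s)}{N(s)D(s)}\,\big(1+\sqrt c\,|\zeta-s|\big)^2,\qquad\zeta\in\Gamma_s .
\end{equation}

\textbf{Estimate on $\Sigma_-$.} For $\rho\leq0$ and $t\geq0$,
\[
\re\big(\Phi(s-t)-\Phi(s)\big)=c\big(t-e^\rho\cos\alpha\,(1-e^{-t})\big)\geq c(t-1+e^{-t})\geq\frac c3\min\{t,t^2\}.
\]
Therefore
\[
\int_{\Gamma_s}|e^{\Phi(s)-\Phi(\zeta)}|\big(1+\sqrt c\,|\zeta-s|\big)^2|d\zeta|\lesssim c^{-1/2}.
\]

\textbf{Estimate on $\Sigma_+$.} Let $\rho\geq0$. For $0\leq\alpha'\leq\alpha\leq\pi$ we have
\[
\cos\alpha'-\cos\alpha=2\sin\frac{\alpha+\alpha'}2\,\sin\frac{\alpha-\alpha'}2\geq2\sin^2\frac{\alpha-\alpha'}2\geq\frac{(\alpha-\alpha')^2}8 .
\]
Hence, on the vertical part of the path,
\[
\re\big(\Phi(\rho+i\alpha')-\Phi(s)\big)\geq\frac{ce^\rho(\alpha-\alpha')^2}8 .
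\]
On the horizontal part we use $\cos\delta\geq1/2$, $c(1-\cos\delta)\leq R^2/2$ and $c\geq4R^4$ to get
\[
\re\big(\Phi(\rho+t+i\delta)-\Phi(\rho+i\delta)\big)=c\big(e^\rho\cos\delta\,(e^t-1)-t\big)\geq\frac{ce^\rho t^2}4-\frac{R^2t}2\geq\frac{ce^\rho t^2}8-\frac18 .
\]
Combining these two bounds, $\re(\Phi(\zeta)-\Phi(s))\geq\frac18ce^\rho|\zeta-s|^2-\frac18$ on all of $\Gamma_s$. Therefore
\[
\int_{\Gamma_s}|e^{\Phi(s)-\Phi(\zeta)}|\big(1+\sqrt c\,|\zeta-s|\big)^2|d\zeta|\lesssim c^{-1/2}e^{-\rho/2}.
\]

In both cases, \eqref{eq:slow} gives
\[
|\mc T_\pm F|\lesssim\|F\|_Y\,\frac{\eta}{\sqrt c\,ND}=\|F\|_Y\,\frac{h^2\eta}N .
\]
The theorem follows because $h\leq R^{-1/2}$.
\end{proof}

\section{Nonlinear Estimates}\label{sec:nonlinear}

We first bound the primitive $r$ and the coefficients in \eqref{eq:H}.

\begin{lemma}\label{lem:r}
For $g\in X_\pm$, the function $r$ in \eqref{eq:defs} is holomorphic, $r'=g$, and
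\[
|g|\leq R^{-1/2}\|g\|_X\frac bN,\qquad|r|\lesssim\|g\|_X(\sqrt c\,N)^{-1/2}\leq R^{-1/2}\|g\|_X .
\]
Moreover, $|r|\lesssim\|g\|_X\,\eta$ for $|\rho|\geq1$.
\end{lemma}

\begin{proof}
The bound for $g$ follows from $h\leq R^{-1/2}$ and $\eta\leq b$. At a point $s\pm t$, $t\geq0$, whose real part has modulus $\rho'$, we have
\[
N\geq\max\big\{N(s),\min\{\rho',1\}\big\},\qquad D\geq\min\{\rho',1\}.
\]
Hence
\[
|r(s)|\leq\|g\|_X\,c^{-1/4}\bigg(\int_0^1\frac{d\rho'}{\sqrt{\rho'}\max\{N(s),\rho'\}}+\int_1^\infty e^{-\rho'/2}\,d\rho'\bigg)\lesssim\|g\|_X\,c^{-1/4}N(s)^{-1/2}.
\]
For $|\rho|\geq1$ we simply integrate the bound $|g|\leq\|g\|_X\,\eta$.
\end{proof}

\begin{lemma}\label{lem:m}
Let $|\kappa|\leq1$, and write $m=m_0\,e^{\sigma(r+r^*)}$, where $m_0$ is the value of $m$ for $g=0$. On $\Sigma$,
\[
|\omega|\lesssim\frac bN,\qquad|1+\omega|\lesssim\frac1N,\qquad|m_0|\lesssim|\mc A(a,\kappa)|\,h\min\{1,e^{-\rho}\}.
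\]
\end{lemma}

\begin{proof}
For $0<\alpha<\pi$ we have $|1-e^s|\approx N(s)\max\{1,e^\rho\}$. This gives the first two bounds. By \eqref{eq:A},
\begin{equation}\label{eq:m0}
m_0=\mc A(a,\kappa)\,c^{-\sigma\lambda/2}\,(1-e^{-2i\theta})^{\sigma\ov\lambda}\,(1-e^s)^{-\sigma\lambda}\,(1-e^{s-2i\theta})^{-\sigma\ov\lambda}.
\end{equation}
Since $\re(\sigma\lambda)=1/2$ and $|\kappa|\leq1$, it follows that
\[
|m_0|\lesssim|\mc A(a,\kappa)|\,c^{-1/4}\Big(\frac\theta{N(s)N(s^*)}\Big)^{1/2}\min\{1,e^{-\rho}\}.
\]
Finally, $|s|+|s^*|\geq2\theta$ implies $\max\{N(s),N(s^*)\}\gtrsim\theta$, so that $N(s)N(s^*)\gtrsim\theta D(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
Let $\|g\|_X\leq B_1$, with $B_1$ to be chosen. If $R$ is large in terms of $B_1$, Lemma~\ref{lem:r} gives $|r|\leq1$ and $|g|\leq b/N$. By Lemma~\ref{lem:m}, with constants independent of $B_1$,
\[
|m|\lesssim h\min\{1,e^{-\rho}\},\qquad|P|\lesssim\frac bN,\qquad|P^*|\lesssim\frac bD .
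\]
Since $b\min\{1,e^{-\rho}\}\leq\eta$, we obtain $\|m\omega\|_X\leq C_2$ with $C_2=C_2(\sigma)$. Each of the three terms of $F$ is $O(b/(ND))$, so $\|F\|_Y\lesssim1$. By Theorem~\ref{thm:linear},
\[
\|\mc H_\pm(g)\|_X\leq C_2+CR^{-1/2}.
\]
We take $B_1=C_2+1$. Then the ball is mapped into itself for large $R$.

Now let $g_1,g_2$ belong to the ball, and set $e=R^{-1/2}\|g_1-g_2\|_X$. Lemma~\ref{lem:r} gives
\[
|r_1-r_2|\lesssim e,\qquad|P_1-P_2|\leq e\,\frac bN,\qquad|m_1-m_2|\lesssim e\,h\min\{1,\exp(-\rho)\}.
\]
Hence $\|(m_1-m_2)\omega\|_X+\|F_1-F_2\|_Y\lesssim e$, and
\[
\|\mc H_\pm(g_1)-\mc H_\pm(g_2)\|_X\lesssim R^{-1/2}\|g_1-g_2\|_X .
\]
So $\mc H_\pm$ is a contraction for $R\geq R_2$. The bounds on the fixed point were obtained above and in Lemma~\ref{lem:r}, and $f$ solves \eqref{eq:f} by Lemma~\ref{lem:equivalence}.

It remains to check continuity. For fixed $c$, $\theta$ and $R$, the function $\log(1-e^s)-\log(1-e^{s-2i\theta})$ is bounded on $\Sigma$. By \eqref{eq:m0}, a small change of $(a,\kappa)$ multiplies $m_0$ by a function uniformly close to $1$. Therefore $\mc H_\pm(g)$ is continuous in $(a,\kappa)$ with values in $X_\pm$, and so is the fixed point.
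\end{proof}

\section{Localization}\label{sec:localization}

We prove Theorem~\ref{thm:localization} by showing that the profile is stable up to finitely many directions, and that these directions can be controlled by compactly supported perturbations. This is a standard strategy for parabolic blow-up; see for instance \cite{CRS}. It needs no information on the unstable eigenvalues. In this section constants may depend on all the parameters and on $U$.

Let $\mc X$ be the real Banach space of radial, complex-valued functions in $C_0(\R^d)$. The semigroup $E(t)=\exp(te^{-i\theta}\Delta)$ acts on $\mc X$ by convolution with a kernel of $L^1$ norm $(\cos\theta)^{-d/2}$. The map $\mc N(u)=-e^{-i\phi}|u|^{2\sigma}u$ is of class $C^1$ on $\mc X$, and
\begin{equation}\label{eq:DN}
|D\mc N(u)v|\leq(2\sigma+1)|u|^{2\sigma}|v|\qquad\text{pointwise}.
\end{equation}
For $\gamma=0$, the solution with datum $U$ is $u_*(x,t)=(1-t)^{-\lambda}U(x/\sqrt{1-t})$.

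Fix $0<\tau<1/2$ with $\tau^{\lambda_0}(\cos\theta)^{-d/2}\leq1/2$. By the implicit function theorem applied to Duhamel's formula, for $(\gamma,u_0)$ near $(0,U)$ the solution $u$ exists on $[0,1-\tau]$ and is a $C^1$ function of $(\gamma,u_0)$ with values in $C([0,1-\tau];\mc X)$. We define
\[
\mc R(\gamma,u_0)=\tau^\lambda u(\sqrt\tau\,\cdot\,,1-\tau).
\]
Then $\mc R(0,U)=U$. Let $\mc L$ be the derivative of $\mc R(0,\cdot)$ at $U$.

\begin{lemma}\label{lem:dichotomy}
There exist $\varrho\in(1/2,1)$ and a finite-dimensional subspace $\mc Y\subset\mc X\cap C_c^\infty(\R^d)$ with the following property. Let $\mc S$ be the space of sequences $\mathbf v=(v_n)_{n\geq0}$ in $\mc X$ with $\|\mathbf v\|_{\mc S}=\sup_n\varrho^{-n}\|v_n\|<\infty$. For every $z\in\mc X$ and $\mathbf e\in\mc S$ there is a unique $\mathbf v\in\mc S$ such that
\[
v_{n+1}=\mc Lv_n+e_n\quad(n\geq0),\qquad v_0\in z+\mc Y .
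\]
It depends linearly on $(z,\mathbf e)$, and $\|\mathbf v\|_{\mc S}\leq C(\|z\|+\|\mathbf e\|_{\mc S})$.
\end{lemma}

\begin{proof}
If $v(t)$ solves the equation linearized around $u_*$ with datum $v_0$, then
\[
\mc Lv_0=\tau^\lambda\bigg[E(1-\tau)v_0+\int_0^{1-\tau}E(1-\tau-t)\,D\mc N(u_*(t))v(t)\,dt\bigg](\sqrt\tau\,\cdot).
\]
The first term defines an operator of norm at most $1/2$. We claim that the second is compact. By \eqref{eq:DN}, for $\|v_0\|\leq1$ the functions $D\mc N(u_*(t))v(t)$ are bounded by $C\ang x^{-2}$. Given $\epsilon>0$, the integrals over $[0,1-\tau-\epsilon]$ are therefore equicontinuous and decay uniformly at infinity, so they form a precompact set. The remaining integrals are $O(\epsilon)$. This proves the claim.

Consequently the spectrum of the complexification of $\mc L$ outside the closed disc of radius $1/2$ consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(1/2,1)$ so that the circle of radius $\varrho$ misses the spectrum. We obtain an invariant splitting $\mc X=\mc X_s\oplus\mc X_u$ with $\dim\mc X_u<\infty$, and numbers $\varrho_1<\varrho<\varrho_2$, such that
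\[
\|\mc L^n|_{\mc X_s}\|\leq C\varrho_1^n,\qquad\|(\mc L|_{\mc X_u})^{-n}\|\leq C\varrho_2^{-n}.
\]
The solutions of the recurrence that lie in $\mc S$ are exactly
\[
v_n^u=-\sum_{j\geq n}\mc L^{n-1-j}e_j^u,\qquad v_n^s=\mc L^nv_0^s+\sum_{j<n}\mc L^{n-1-j}e_j^s,
\]
with $v_0^s\in\mc X_s$ arbitrary. Since $\mc X\cap C_c^\infty$ is dense in $\mc X$, it contains a complement $\mc Y$ of $\mc X_s$. The condition $v_0^s+v_0^u\in z+\mc Y$ then determines $v_0^s$ as a bounded linear function of $z-v_0^u$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:localization}]
Let $\chi\in C_c^\infty(\R^d)$ be radial, with $0\leq\chi\leq1$ and $\chi=1$ on a large ball. Then $z=(\chi-1)U$ is as small as we wish in $\mc X$. We solve
\[
v_{n+1}=\mc Lv_n+e_n(v_n),\qquad e_n(v):=\mc R(\tau^n\gamma,U+v)-U-\mc Lv,\qquad v_0\in z+\mc Y .
\]
We have $\|e_n(0)\|\leq C\tau^n|\gamma|\leq C\varrho^n|\gamma|$. Since $\mc R$ is of class $C^1$, the Lipschitz constant of $e_n$ on the ball $\|v\|\leq\epsilon$ tends to zero as $\epsilon,\gamma\to0$, uniformly in $n$. By Lemma~\ref{lem:dichotomy} and the contraction principle, there is a solution $\mathbf v$ in a small ball of $\mc S$, provided that $\|z\|$ and $|\gamma|$ are small.

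Let $u_0=U+v_0$. This function belongs to $\chi U+\mc Y$, so it is radial, smooth and compactly supported. Let $u$ be the corresponding solution. The function
\[
u^{(n)}(x,t')=\tau^{n\lambda}\,u\big(\tau^{n/2}x,\,1-\tau^n+\tau^nt'\big)
\]
solves \eqref{eq:cgl} with $\tau^n\gamma$ in place of $\gamma$. By induction on $n$, it has datum $U+v_n$ and exists for $0\leq t'\leq1-\tau$. Hence $u$ exists on $[0,1)$. By Lipschitz dependence on the datum and on $\gamma$,
\[
\|u^{(n)}(t')-u_*(t')\|_{L^\infty}\leq C\varrho^n,\qquad0\leq t'\leq1-\tau .
\]
For $1-t=\tau^n(1-t')$, this is \eqref{eq:blowup} with $T=1$ and $\nu=\log\varrho/\log\tau$.
\end{proof}

\appendix

\section{Global Existence in Low Dimension}\label{app:global}

The following result is classical \cite{DGL,GV1,GV2}. We include the short argument because it gives the lower bound in Corollary~\ref{cor:dimension}.

\begin{proposition}
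Let $d\geq2$, $|\theta|<\pi/2$ and $\cos\phi\geq0$, and assume \eqref{eq:subcritical}. Then every $u_0\in C_c^\infty(\R^d)$ generates a global solution of \eqref{eq:cgl}.
\end{proposition}

\begin{proof}
Choose a finite $q\geq2$ with $q>\sigma d$ and $q(1-\cos\theta)\leq2$. As long as $u$ is bounded, it is a strong solution in $L^2$. We have
\[
\nabla(|u|^{q-2}\ov u)=\frac q2|u|^{q-2}\nabla\ov u+\frac{q-2}2|u|^{q-4}\ov u^2\nabla u,
\]
and hence
\[
\re\big(e^{-i\theta}\nabla u\cdot\nabla(|u|^{q-2}\ov u)\big)\geq\tfrac12\big(q\cos\theta-(q-2)\big)|u|^{q-2}|\nabla u|^2\geq0 .
\]
Multiplying \eqref{eq:cgl} by $|u|^{q-2}\ov u$ therefore gives $\|u(t)\|_{L^q}\leq e^{\gamma t}\|u_0\|_{L^q}$. The semigroup $E(t)$ maps $L^{q/(2\sigma)}$ to $L^\infty$ with norm at most $Ct^{-\sigma d/q}$. By Duhamel's formula,
\[
\|u(t)\|_{L^\infty}\leq C\|u_0\|_{L^\infty}+C\int_0^t\Big(|\gamma|+(t-t')^{-\sigma d/q}\|u(t')\|_{L^q}^{2\sigma}\Big)\|u(t')\|_{L^\infty}\,dt' .
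\]
Since $\sigma d<q$, the singular Gronwall inequality bounds $u$ on every finite time interval.
\end{proof}

\end{document}
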